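\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\F}{\mathscr F}
\newcommand{\cN}{\mathcal N}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}

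\title[Least dimension of positive entropy actions]{The least dimension of a positive entropy action by a lattice in a split Lie group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a lattice in a split simple Lie group $G$ of rank at least $2$, and let $v(G)$ be the least dimension of a flag manifold of $G$. Suppose $\Gamma$ acts smoothly on a closed manifold $M$ with $\dim M\le v(G)+2$ and some element has positive topological entropy. We prove that the action preserves a probability measure of positive entropy, and that a finite-index subgroup of $\Gamma$ has an infinite action by automorphisms on a torus of dimension at most $\dim M$. The dimension bound is sharp. This determines the least dimension of a positive entropy action for every such lattice. For $G=\SL(n,\R)$ it is $n$ if $\Gamma$ is commensurable with a conjugate of $\SL(n,\Z)$ and $n+2$ otherwise, which answers a question of Brown and Lee.
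\end{abstract}

\maketitle

\section{Introduction}

Margulis superrigidity describes the linear representations of a lattice $\Gamma$ in a higher-rank simple Lie group $G$. The Zimmer program seeks a comparable description of the smooth actions of $\Gamma$ on closed manifolds $M$. Let $v(G)$ be the least codimension of a proper parabolic subgroup of $G$. For $G=\SL(n,\R)$, where $v(G)=n-1$, the following is known.
\begin{enumerate}
\item (\textit{Dimension less than $v(G)$.}) All actions are finite, by Brown, Fisher and Hurtado \cite{BFH}.
\item (\textit{Dimension $v(G)$.}) Infinite actions are projective, by Brown, Rodriguez Hertz and Wang \cite{BRW3}.
\item (\textit{Dimension $v(G)+1$.}) Brown and Lee \cite{BL} studied \emph{positive entropy actions}, meaning $C^\infty$ actions in which some element has positive topological entropy. They showed that only lattices commensurable with a conjugate of $\SL(n,\Z)$ have such actions, and for $n\ge4$ they found an absolutely continuous invariant measure. Rodriguez Hertz and Wang \cite{RW1} have since classified all real-analytic actions in this dimension.
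\end{enumerate}
The invariant measures of \cite{BL} are obtained for split $G$ when $\dim M\le v(G)+1$, with the exception of most nonuniform lattices in groups of rank $2$. Here we remove the exception and treat dimension $v(G)+2$, which is the last dimension in which such a theorem can hold.

\subsection{Main results for lattices in $\SL(n,\R)$}

\subsubsection{Motivation: actions induced from flows}
Toral automorphisms are not the only source of entropy in low dimensions. The following is an instance of Stuck's induction construction \cite{St}; compare \cite[Ex.~1.10]{BL}.

\begin{example}\label{ex}
Let $Q<G$ be parabolic of codimension $v(G)$, and let $\psi\colon Q\to\R$ be the logarithm of its modular function. Let $Q$ act through $\psi$, by the geodesic flow, on the unit tangent bundle $T^1\Sigma$ of a closed hyperbolic surface. Then $M=G\times_QT^1\Sigma$ is a closed connected $G$-manifold of dimension $v(G)+3$. Every lattice $\Gamma$ has an element conjugate to some $q\in Q$ with $\psi(q)\neq0$. This element acts on one fiber of $M\to G/Q$ as the time-$\psi(q)$ map of the flow, so it has positive entropy. There is no $\Gamma$-invariant probability measure on $M$, because there is none on $G/Q$.
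\end{example}

\subsubsection{The least dimension}
Let $e(\Gamma)$ be the least dimension of a closed manifold, not necessarily connected, that carries a positive entropy action of $\Gamma$. Brown and Lee ask for its value when $\Gamma<\SL(n,\R)$ has $\Q$-rank at most $n-2$ \cite[Question~1.2]{BL}. The answer is the same for all these lattices.

\begin{corollary}\label{cor:SL}
Let $\Gamma$ be a lattice in $\SL(n,\R)$, $n\ge3$. Then $e(\Gamma)=n$ if $\Gamma$ is commensurable with a conjugate of $\SL(n,\Z)$, and $e(\Gamma)=n+2$ otherwise.
\end{corollary}

\subsection{Actions by lattices in split groups}
We take $G$ to be algebraically simply connected. A lattice in any other connected linear simple group, such as $\SO(p,q)^\circ$, may be pulled back to such a group.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a lattice in an $\R$-split simple group $G$ of rank at least $2$. Let $\alpha\colon\Gamma\to\Diff^\infty(M)$ be a positive entropy action on a closed manifold of dimension $d\le v(G)+2$. Then the following hold.
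\begin{enumerate}
\item There is an ergodic $\alpha(\Gamma)$-invariant probability measure $\nu$ such that $h_\nu(\alpha(\gamma))>0$ whenever $\Ad\gamma$ has an eigenvalue off the unit circle.
\item There is a nontrivial irreducible representation $V$ of $G$, with $\dim V\le d$, in which a finite-index subgroup of $\Gamma$ preserves a lattice.
\item If $\dim V=d$, then $\nu$ is absolutely continuous. Moreover, on an invariant set of positive $\nu$-measure, a finite-index subgroup of $\Gamma$ is measurably conjugate to an affine action on $\T^d$ or $\T^d/\{\pm1\}$ with Haar measure.
\end{enumerate}
\end{theorem}

Conclusion (3) covers $\SL(3,\Z)$ on $3$-manifolds, and lattices in $\SO(n,n)$, $n\ge4$, and $\SO(n,n+1)$, $n\ge3$, in the dimension of the defining representation. Both cases are left open in \cite{BL}.

Let $d(\Gamma)$ be the least $d$ such that a finite-index subgroup of $\Gamma$ has a representation into $\GL(d,\Z)$ with infinite image. By superrigidity, the induced action of $\Gamma$ on finitely many copies of $\T^d$ has positive entropy. Theorem~\ref{thm:main} and Example~\ref{ex} therefore give Corollary~\ref{cor:SL} and its general form.

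\begin{corollary}\label{cor:e}
For every lattice $\Gamma$ in an $\R$-split simple group $G$ of rank at least $2$,
\[e(\Gamma)=\min\{d(\Gamma),\,v(G)+3\}.\]
\end{corollary}

For example, every lattice in the split group $F_4$, $E_6$, $E_7$ or $E_8$ has $e(\Gamma)=18$, $19$, $30$ or $60$, respectively. Our proof needs infinite smoothness and one-dimensional root spaces, and it does not settle the following.

\begin{question}
Does Corollary~\ref{cor:e} hold for non-split simple groups, or for $C^r$ actions with $1<r<\infty$?
\end{question}

\section{The suspension space and the main technical results}

\subsection{Standing hypotheses and notation}

\begin{hypothesis}\label{hyp}
$G=\mathbf G(\R)$, where $\mathbf G$ is simply connected, almost $\R$-simple and of $\R$-rank at least $2$. The group $\Gamma<G$ is a lattice, $M$ is a closed manifold, and $\alpha\colon\Gamma\to\Diff^\infty(M)$ is an action.
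\end{hypothesis}

Let $X=(G\times M)/\Gamma$ be the suspension, with its left $G$-action and its projection $p\colon X\to B=G/\Gamma$. Invariant probability measures for $G$ on $X$ correspond to those for $\Gamma$ on $M$. We write $h_\mu(g\mid\F)$ for the entropy of $g$ relative to $B$, called the \emph{fiber entropy}.

Fix a maximal connected $\R$-split torus $A<G$, with roots $\Phi$ and root groups $U^\beta$. We call a probability measure on $X$ \emph{admissible} if it is $A$-invariant and $A$-ergodic, projects to Haar measure on $B$, and has positive fiber entropy for some element of $A$.

\subsection{Three technical theorems}
Theorem~\ref{thm:main} is the combination of the next three statements, all under Hypothesis~\ref{hyp}. This division of the problem is that of \cite[\S2]{BL}. The first statement puts no restriction on $\dim M$, and $G$ need not be split.

\begin{theorem}\label{thm:A}
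If $\htop(\alpha(\gamma))>0$ for some $\gamma\in\Gamma$, then $X$ carries an admissible measure.
\end{theorem}

\begin{theorem}\label{thm:B}
If $G$ is split and $\dim M\le v(G)+2$, then every admissible measure is $G$-invariant.
\end{theorem}

\begin{theorem}\label{thm:C}
Let $G$ be split, let $\dim M\le v(G)+2$, and let $\mu$ be a $G$-invariant admissible measure. Then conclusions \textup{(1)--(3)} of Theorem~\ref{thm:main} hold for the corresponding measure $\nu$ on $M$.
\end{theorem}

\subsection{Methods and their sources}
A counterexample to Theorem~\ref{thm:B} would look like Example~\ref{ex} with the flow direction removed. The central step, Proposition~\ref{prop:center}, shows that such a flow cannot exist even measurably unless some fiberwise Lyapunov exponent vanishes.

Several ideas are borrowed. The use of property (T) on functions concentrated near a diagonal goes back to Zimmer \cite{Zi2} and Furman--Shalom \cite{FS}. The commutator argument in \S\ref{ss:II} is modeled on the high entropy method \cite{EK}, and the homoclinic sets there are modeled on \cite{KRH}. The construction of translations in \S\ref{ss:transl} follows the Katok--Spatzier argument, as used in \cite{KRH,BL}.

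Rodriguez Hertz and Wang \cite{RW2} obtained homogeneous models for real-analytic actions preserving an ergodic volume, and they announce there an extension to all invariant measures. Their charts converge by analyticity. Lemma~\ref{lem:smooth} below is a finite-jet counterpart of their comparison of charts.

\section{Preliminaries and auxiliary results}

\subsection{Conventions}
Embed $M$ in some $\R^D$, and identify each fiber of $p$ with $M$ by means of a Siegel fundamental domain. For $g$ in a compact set, the logarithm of the $C^k$ norm of $g$ on the fiber over $b$ is bounded by an $L^2$ function of $b$ \cite[Prop.~3.3]{BL}. Pesin theory therefore applies along the fibers to measures projecting to Haar measure \cite{BRW2}.

Lyapunov exponents and stable manifolds are always fiberwise. A \emph{typical} point is a point of a conull set, which we shrink as needed.

\subsection{Entropy and leafwise measures}
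Let $G$ be split and $\mu$ admissible. For a nonzero functional $\chi$ on $A$, let $E^\chi$ be the sum of the Lyapunov spaces with exponent on the ray $\R_{>0}\chi$, and let $W^\chi(x)$ be the corresponding coarse Lyapunov manifold. Let $E^0$ be the Lyapunov space of the zero functional.

\begin{proposition}\label{prop:facts}
Let $\beta,\beta'\in\Phi$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item We have $h_\mu(a\mid\F)=\sum_\chi c_\chi\max\{\chi(a),0\}$, with one term for each ray. Here $c_\chi>0$ exactly when the leafwise measures on $W^\chi$ are nonatomic.
\item The leafwise measure on $U^\beta W^\beta(x)$ is almost surely not carried by $W^\beta(x)$.
\item If $E^\beta=0$, then $\mu$ is $U^\beta$-invariant.
\item If $\dim E^\beta=1$ and $c_\beta>0$, then the leafwise measures on $U^\beta$-orbits are nonatomic.
\item If the leafwise measures on $U^\beta$- and $U^{\beta'}$-orbits are nonatomic and $\beta+\beta'\in\Phi$, then $\mu$ is $U^{\beta+\beta'}$-invariant.
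\end{enumerate}
\end{proposition}

Parts (a) and (b) follow from the product formula and the coarse Abramov--Rokhlin formula of \cite[\S13]{BRW2}. Part (c) is \cite[Prop.~5.1]{BRW1}, and (e) is the high entropy theorem \cite{EK}; see \cite[Thm.~3.13]{BL}. Part (d) is \cite[Prop.~6.4]{BL}. It is stated there with the assumption $\dim M=v(G)+1$, which its proof in \cite[\S6.4]{BL} does not use.

\begin{lemma}\label{lem:pinsker}
Let $\Z\ltimes U$ preserve a probability measure, where the generator $T$ of $\Z$ contracts the connected Lie group $U$. If $T$ has zero entropy, then $U$ acts trivially.
\end{lemma}

\begin{proof}
Bounded functions $f$ that are Lipschitz along $U$-orbits are dense in $L^2$. For almost every $c$, the set $\{|f-c|<\epsilon\}$ has measure $O(\epsilon)$. Fix $u\in U$. By Borel--Cantelli, for almost every $x$ and all large $n$, either both or neither of $T^nx$ and $T^nux$ lie in $\{f<c\}$. So $u$ fixes every tail event of this two-state process. When the entropy is zero, $\{f<c\}$ is itself a tail event.
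\end{proof}

\subsection{Slow coordinates}
We use the last component of the normal form coordinates of Kalinin and Sadovskaya \cite[Thms.~2.3 and 2.5]{KS}.

\begin{lemma}\label{lem:slow}
Let $W(x)$ be the stable or a strong stable manifold of $c\in A$. Let $E(x)\subset T_xW(x)$ be the Oseledets space whose exponent is closest to $0$. There is a unique measurable family of $C^\infty$ submersions $t_x\colon W(x)\to E(x)$ such that $t_x(x)=0$, the derivative $D_xt_x$ is the Oseledets projection, and $t_{cx}\circ c=Dc\circ t_x$.

The family is equivariant under the measure-preserving centralizer of $c$ in $G$. For typical $y\in W(x)$, the map $t_y$ is an affine function of $t_x$. The level sets of $t_x$ are the next strong stable manifolds. If $E=TW$, then $t_x$ is a diffeomorphism.
\end{lemma}

\subsection{Parabolic subgroups of least codimension}\label{ss:Q}
Let $G$ be split and let $Q\supset A$ be parabolic of codimension $v(G)$. In every type, $Q$ corresponds to deleting an end node of the Dynkin diagram. So the connected semisimple part $L$ of its Levi subgroup is simple. Let $N$ be the unipotent radical of $Q$. Let $Z=\{z^t\}$ be the centralizer of $L$ in $A$, parametrized so that $z=z^1$ expands $N$. Then $A=Z(A\cap L)$.

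The group $L$ acts irreducibly and nontrivially on $N/[N,N]$. Hence $(LN,N)$ has relative property (T), by Burger's criterion \cite[Prop.~3.1.2]{Co} and \cite[Thm.~1.2]{CMS}.

\begin{lemma}\label{lem:gap}
In a unitary representation of $ZLN$ without nonzero $N$-fixed vectors, $L$ has no almost invariant vectors.
\end{lemma}

\begin{proof}
If the unit vectors $f_j$ are almost $L$-invariant, then so are the vectors $z^{t_j}f_j$. If $t_j\to\infty$ fast enough, these are almost $N$-invariant as well. This contradicts relative property (T).
\end{proof}

\section{Proof of Theorem~\ref{thm:A}: nonuniform lattices in rank two}

If $\Gamma$ is cocompact or $G$ has rank at least $3$, the theorem is \cite[Thm.~2.3]{BL}. We may thus assume that $G$ has rank $2$, that $\mathbf G$ is defined over $\Q$, and that $\Gamma$ is commensurable with $\mathbf G(\Z)$.

\subsection{Averaging operations}
Call a family of probability measures on $X$ \emph{tame} if the integrals of $e^{\tau d(p(x),\Gamma)}$ are uniformly bounded for some $\tau>0$. We quote three results of \cite{BL}.
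\begin{enumerate}[label=(A\arabic*)]
\item Fiber entropy is upper semicontinuous along tame sequences of $g$-invariant measures \cite[Prop.~3.19]{BL}.
\item Suppose a tame measure is invariant under $A_0\subset\ker\beta$, $\beta\in\Phi$, and has positive fiber entropy for an element of $A_0$. Then there is another such measure that is also invariant under the coroot group of $\beta$ \cite[Cor.~3.23]{BL}.
\item If there is a tame $A$-invariant measure with nonzero fiber entropy, then there is an admissible measure \cite[Prop.~3.27]{BL}.
\end{enumerate}
Suppose a semisimple element has positive fiber entropy for a tame measure. After averaging over the compact group generated by its elliptic part, the same is true of its hyperbolic part; see \cite[\S5.1]{BL}.

By \cite[Prop.~4.2]{BL} we may take $\gamma$ semisimple. Passing to a power, we have $\gamma\in T=\mathbf T(\R)^\circ$ for a maximal $\Q$-torus $\mathbf T$.

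\subsection{Case I: $\mathbf T$ is $\Q$-anisotropic}
The orbit $T\Gamma\subset B$ is compact. Apply the variational principle to $\alpha(\gamma)$ and average over $T$, using (A1). We obtain a compactly supported $T$-invariant measure with positive fiber entropy for an element of the split part $A_0$ of $T$. Conjugate so that $A_0\subset A$.

If $A_0=A$, apply (A3). Otherwise $A_0$ lies in the kernel of a root, since a maximal torus containing a regular element of $A$ contains $A$. Then apply (A2) and (A3).

\subsection{Case II: $\mathbf T$ is $\Q$-isotropic}
Let $\{s^t\}\subset T$ come from a nontrivial $\Q$-cocharacter, and let $U$ be its expanding horospherical group. Then $Y=U\Gamma\subset B$ is a compact nilmanifold, and $\gamma$ preserves its Haar measure $m_Y$.

\begin{proposition}\label{prop:nil}
Some $\gamma$-invariant measure $\mu_0$ projecting to $m_Y$ satisfies $h_{\mu_0}(\gamma\mid\F)>0$.
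\end{proposition}

\begin{proof}
Suppose not. By the relative variational principle \cite{LW}, $m_Y$-almost every fiber has zero topological entropy under $\gamma$. Fix $\eta,\epsilon>0$. Let $Y_n$ be the set of points of $Y$ whose fiber is covered by at most $e^{\eta n}$ sets whose images under $1,\gamma,\dots,\gamma^n$ all have diameter at most $\epsilon$. Then $m_Y(Y_n)\to1$.

We use Mal'cev's law. Put $u_0=y$, $v_0=y'$, $u_{k+1}=u_kv_k$ and $v_{k+1}=v_ku_k$. In a nilpotent group of class $c$ we have $u_c=v_c$, because by induction $u_{c-1}$ and $v_{c-1}$ agree modulo the center. One of the two words ends in $y'$ and the other in $y$. So $U$ satisfies a law $w_1y'=w_2y$ with positive words $w_1,w_2$.

Let $\Omega\subset U$ be the unit cube in Mal'cev coordinates for $U\cap\Gamma$. Choose $y,y''\in\Omega$ independently and uniformly, and put $y'=\gamma^{-n}y''\gamma^n$. We claim that $w(y,y')\Gamma$ has law $m_Y$ for every nonempty positive word $w$. Suppose $y$ occurs $i\ge1$ times in $w$, and fix $y'$. If $y$ has coordinates $(t_j)$, then the $j$th coordinate of the representative of $w\Gamma$ in $\Omega$ is $it_j$ plus a function of $t_1,\dots,t_{j-1}$, modulo $1$. This proves the claim in that case. If $w=y'^{\,i}$, then $w\Gamma=\gamma^{-n}y''^{\,i}\Gamma$, and the claim follows from the first case.

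For large $n$ we can therefore choose $y,y''$ so that $w\Gamma\in Y_n$ for every nonempty suffix $w$ of $w_1y'$ or $w_2y$. Rewrite the law as
\[\gamma^n=y''^{-1}\,\gamma^n\,w_1^{-1}\,w_2\,y,\]
and apply the factors on the right, one at a time, to the fiber over the identity coset. There are boundedly many factors. Each is an element of $\Omega^{\pm1}$, or a power $\gamma^n$ starting over $Y_n$, or a power $\gamma^{-n}$ ending over $Y_n$.

Hence $\alpha(\gamma^n)=f_m\circ\dots\circ f_1$, where $m\le Cn$ and the $f_i$ lie in a fixed finite subset of $\alpha(\Gamma)$. Moreover, $M$ is covered by $C_\epsilon e^{C\eta n}$ sets whose images under all $f_i\circ\dots\circ f_1$ have diameter at most $\epsilon$. Here $C$ is independent of $n$, $\eta$ and $\epsilon$.

Fix a $C^\infty$ disc in $M$. If $\epsilon$ is small in terms of $\eta$, then the part of the disc in any one of these sets has image of volume $O(e^{\eta m})$. This is Yomdin's estimate \cite{Yo}; see \cite[Lem.~A.8]{BL} for sequences of maps. Since $\eta$ is arbitrary, every smooth disc has subexponential volume growth under $\alpha(\gamma)$. Newhouse's inequality \cite{New} now gives $\htop(\alpha(\gamma))=0$, a contradiction.
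\end{proof}

The measures $s^t\mu_0$ are $\gamma$-invariant and all have the same fiber entropy. By mixing, their projections $s^tm_Y$ converge to Haar measure as $t\to\infty$.

They also form a tame family for $t\ge0$. Indeed, let $O$ be a bounded neighborhood of $1$ in the parabolic subgroup opposite to $U$. The average of $m_Y$ over $O$ has bounded density on $B$. So the averages of $s^tm_Y$ over the uniformly bounded sets $s^tOs^{-t}$ have uniformly bounded densities, and Haar measure is tame.

By (A1), a limit of $s^t\mu_0$ has positive fiber entropy and projects to Haar measure. Pass to the hyperbolic part of $\gamma$ and conjugate it into $A$. Averaging over $A$ and taking a suitable ergodic component gives an admissible measure. \qed

\section{Measure rigidity and the proof of Theorem~\ref{thm:B}}

Throughout this section $G$ is split and $\dim M\le v(G)+2$. We assume that $\mu$ is admissible but not $G$-invariant, and derive a contradiction.

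\subsection{Counting exponents}

\begin{proposition}\label{prop:count}
There are a parabolic subgroup $Q\supset A$ of codimension $v(G)$ and a functional $\chi\ne0$ with the following properties.
\begin{enumerate}
\item The measure $\mu$ is $N$-invariant, and its leafwise measures are nonatomic along every root group of $L$.
\item We have $h_\mu(a\mid\F)=|\chi(a)|$ for all $a\in A$.
\item Counted with multiplicity, the Lyapunov exponents consist of one positive multiple of each root of the opposite radical $N^-$, and one further exponent $\lambda^\pm$ on each of the rays $\pm\R_{>0}\chi$. In particular $E^0=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Phi'$ be the set of roots whose root groups have nonatomic leafwise measures, and let $k$ be the number of rays with $c_\chi>0$. Since $a$ and $a^{-1}$ have the same fiber entropy, $k\ge2$. Proposition~\ref{prop:facts}(c) and (d), applied to each ray, give
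\begin{equation}\label{eq:count}
|\Phi\smallsetminus\Phi'|+k+\dim E^0\le\dim M\le v(G)+2.
\end{equation}
By (e), the root spaces of $\Phi'$ and $\operatorname{Lie}A$ span a subalgebra, of codimension at most $v(G)$. It is proper. Otherwise, since every root is a sum of two roots, (e) would make $\mu$ invariant under $G$. By \cite[Prop.~6.5]{BL}, such a subalgebra is parabolic of codimension exactly $v(G)$.

So equality holds in \eqref{eq:count}, with $k=2$ and $E^0=0$. The symmetry of entropy forces the two rays to be opposite, which gives (2) and (3). Every root of $N$ is a sum of two roots of $Q$, so (e) gives (1).
\end{proof}

If $L$ has rank at least $2$, then $\mu$ is $L$-invariant by (e). If $L$ has rank $1$ and its roots are not proportional to $\chi$, then $\mu$ is $L$-invariant by (c). In both situations $|\chi|$ is invariant under the Weyl group of $L$, so each root of $L$ is orthogonal or proportional to $\chi$. As $L$ is simple, two cases remain.
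\begin{itemize}
\item[I.] The measure $\mu$ is $L$-invariant and $\chi$ vanishes on $A\cap L$.
\item[II.] The group $G$ has rank $2$ and $\chi$ is a positive multiple of a root $\delta$ of $L$.
\end{itemize}

\subsection{The center of the Levi subgroup}
Let $s\colon X\to S$ be the factor given by the $N$-invariant sets. As $N$ is ergodic on $B$, the maps $p$ and $s$ are independent. Write $\mu_{b,s}$ for the conditional measures of $\mu$ over $B\times S$.

\begin{proposition}\label{prop:center}
If $\mu$ is $ALN$-invariant and $E^0=0$, then $Z$ acts trivially on $S$.
\end{proposition}

\begin{proof}
Suppose not. By ergodicity of $A$, we may rescale the parameter of $Z$ so that $t\mapsto z^ts$ is injective on $[0,1]$ for almost every $s$. Choose independently $x$ with law $\mu$, and $t\in[0,1]$ and $\omega\in[0,1]^D$ uniformly. Put
\[Y=\bigl(p(x),\,z^ts(x),\,\omega\bigr).\]
Then $t$ is independent of $Y$, but is determined by $(x,Y)$.

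Partition each fiber by the dyadic grid of mesh $2^{-k}$ translated by $\omega$, and let $P_k=P_k(x)$ be the cell containing $x$. Let $\kappa_k$ be the conditional law of $t$ given $(P_k,Y)$. By Bayes' formula, its density at $t'\in[0,1]$ is proportional to $w_k(t'-t)$, where
\[w_k(\tau)=\mu_{p(x),\,z^{-\tau}s(x)}(P_k).\]
The function $w_k$ depends only on $(x,\omega)$. By martingale convergence, almost surely $\kappa_k$ tends weakly to the point mass at $t$.

\step{Step 1: the conditional mutual information $I_k=I(t;P_k\mid Y)$ is $o(k)$.}
Choose $a\in A$ with no zero exponent. By Ma\~n\'e's construction (see \cite[\S2.4]{LY}), there is a partition $\mathcal R$ of $X$, of finite entropy, with the following property. If a point in the fiber of $x$ has the same itinerary as $x$ between two visits of $x$ to a fixed Pesin set, then it stays in the Lyapunov charts of $x$ during that time.

Let $R_n$ be the atom of $\bigvee_{|i|\le n}a^i\mathcal R$ containing $x$. By hyperbolicity, its intersection with the fiber of $x$ almost surely shrinks at a definite exponential rate. So for a large integer $C$, with probability tending to $1$, the part of $R_{Ck}$ in that fiber meets at most $2^D$ cells of mesh $2^{-k}$. Hence $H(P_k\mid R_{Ck},Y)=o(k)$.

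Now let $a$ act trivially on $(t,\omega)$. It preserves the $\sigma$-algebra of $Y$, and conditioning on an invariant function does not change a relative entropy. Thus
\[I(t;R_n\mid Y)=H(R_n\mid Y)-H(R_n\mid Y,t)=o(n).\]
Finally, $I_k\le I(t;R_{Ck}\mid Y)+H(P_k\mid R_{Ck},Y)$.

\step{Step 2: almost invariance.}
The sequence $I_k$ is nondecreasing, so there are $k_j\ge2j$ with $I_{k_j+j}-I_{k_j-j}\to0$. Put $\kappa^\pm=\kappa_{k_j\pm j}$. Pinsker's inequality gives $\mathbb E\|\kappa^+-\kappa^-\|\to0$ in total variation.

Let $q$ range over a compact subset of $ZL$. As $q$ commutes with $Z$, it preserves the $\sigma$-algebra of $Y$. So $\kappa_{k_j}\circ q$ is the law of $t$ given $Y$ and $P'=q^{-1}P_{k_j}(qx)$. Let $\Omega$ be the event
\[P_{k_j+j}\subset P'\subset P_{k_j-j}.\]
Its probability tends to $1$ uniformly in $q$, because $q$ is bi-Lipschitz on each fiber and the grid is random. The event $\Omega$ is determined by $(P_{k_j+j},Y)$. On $\Omega$, and given $Y$, each of the three cells determines the next. Therefore
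\[\mathbb E\|\kappa_{k_j}\circ q-\kappa^-\|\le2\,\mathbb P(\Omega^c)+\mathbb E\|\kappa^+-\kappa^-\|\to0 .\]
It follows that the functions $\Theta_j=\kappa_{k_j}([0,t])$ are almost $ZL$-invariant in $L^2$.

\step{Step 3: the contradiction.}
If $\epsilon_j\to0$ slowly enough, then $\Theta_j$ differs by $o(1)$ in $L^2$ from
\[\int_{-\epsilon_j}^0w_{k_j}\Big/\int_{-\epsilon_j}^{\epsilon_j}w_{k_j},\]
which is a function of $(x,\omega)$ alone. By Step 2 and Lemma~\ref{lem:gap}, this differs by $o(1)$ from a function of $(s(x),\omega)$ with values in $[0,1]$. By almost invariance under $Z$, we may replace the latter by its average over $\{z^\tau:0\le\tau\le1\}$. So $\|\Theta_j-F_j(s(x),\omega)\|_2\to0$, where $F_j$ is $1$-Lipschitz along $Z$-orbits.

The pair $(P_{k_j},Y)$ determines $z^ts(x)$ and $\omega$, and it determines $t$ up to an error tending to $0$ in probability. Hence the conditional variance of $\Theta_j$ given $(P_{k_j},Y)$ tends to $0$ in mean. But $\kappa_{k_j}$ is nonatomic, so the conditional law of $\Theta_j$ is uniform on $[0,1]$.
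\end{proof}

\subsection{Case I: the group $A\cap L$ has zero fiber entropy}
Since $S$ is independent of $B$, the group $A\cap L$ has zero entropy on $S$. By Lemma~\ref{lem:pinsker}, $L$ acts trivially on $S$. By Proposition~\ref{prop:center}, so does $A$. Thus $S$ is a point, and $N$ is ergodic on $X$.

Let $X\to X'\to B$ be the maximal relatively distal factor for $N$ \cite{Zi1}. The tower of compact extensions defining it is canonical, hence invariant under $ALN$. The group $N$ is ergodic on the relative product $(X\times_{X'}X,\lambda)$.

At each stage of the tower, $L^2$ of the extension is a countable orthogonal sum of $N$-isotypic modules over the previous stage. These have finite rank because $N$ is ergodic. The connected group $A$ permutes them, so by strong continuity it fixes each one. Each stage is thus a compact extension for $A$ too, and $X'$ has zero entropy over $B$. So $X\ne X'$, and by ergodicity the diagonal is $\lambda$-null.

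Let $L_0\subset L$ be the subgroup generated by a pair of opposite root groups. By Lemma~\ref{lem:gap}, $L$ has a spectral gap on $L^2_0(\lambda)$. Then so does $L_0$, since some tensor power of this representation is tempered; see \cite{Ne}. Fix a small symmetric neighborhood $O$ of $1$ in $L_0$ and a large element $a\in A\cap L_0$. The average of $al$ over $l\in O$ has norm $\theta<1$ on $L^2_0(\lambda)$.

Let $g_i=al_i\cdots al_1$, with $l_1,l_2,\dots$ independent and uniform in $O$. The elements $g_i^{-1}$ trace a uniform quasi-geodesic in the hyperbolic plane. So there are a fixed compact set $\Omega\subset L_0$ and a random $l\in L_0$ such that $g_i\in\bigcup_{0\le j\le2i}\Omega a^jl$ for all $i$.

Let $\mathcal P$ be the partition of $X$ given by a finite partition of $M$, and let $\Delta$ be the set of pairs lying in a common atom. If the mesh is small, then $\theta'=\theta+\lambda(\Omega\Delta)<1$. The compression of the averaging operator to $\Omega\Delta$ has norm at most $\theta'$. Since $\lambda$ is invariant under $l$, we get
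\[\lambda\{w:a^jw\in\Delta\text{ for }0\le j\le2n\}\le\mathbb P\bigl(g_iw\in\Omega\Delta\text{ for }0\le i\le n\bigr)\le\theta'^{\,n}.\]
By Jensen's inequality, $H\bigl(\bigvee_{j=0}^{2n}a^{-j}\mathcal P\mid X'\bigr)\ge-n\log\theta'$. Thus $h_\mu(a\mid\F)>0$, contradicting $\chi(a)=0$.

\subsection{Case II: entropy along the root of $L$}\label{ss:II}
Here $\mu$ is not yet known to be $L$-invariant. Let $\beta$ be the root of $N$ for which $\{\delta,\beta\}$ is a base of $\Phi$. Let $N'\subset N$ be generated by the other root groups of $N$. All coarse Lyapunov spaces are lines. Write $E^\pm$ and $W^\pm$ for the spaces and manifolds of $\lambda^\pm$, and $W^s_c$ for the stable manifolds of $c\in A$.

Fix $b\in A\cap L$ close to $1$ with $\delta(b)>0$. The stable manifolds $H^\pm$ of $zb^{\mp1}$ are hypersurfaces of the fibers, with slow coordinates $t_x^\pm\colon H^\pm(x)\to E^\pm(x)$. Since $b$ is close to $1$,
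\begin{equation}\label{eq:level}
\text{points in one level set of }t^\pm_x\text{ are exponentially asymptotic under }z.
\end{equation}
Choose $c'\in A$ that contracts $U^{-\beta}$ and $U^\delta N'$. The surfaces $W^s_{c'}(x)\subset H^+(x)$ are tangent to $E^{-\beta}\oplus E^+$ and are permuted by $U^\delta N'$. The curve $W^{-\beta}(x)$ is the path component of $x$ in $W^s_{c'}(x)\cap W^s_z(x)$. As $U^\delta$ commutes with $z$, we have
\begin{equation}\label{eq:u}
uW^{-\beta}(x)=W^{-\beta}(ux)\quad\text{if }u\in U^\delta\text{ and both }x,ux\text{ are typical}.
\end{equation}
Let $\sigma_x$ be the $Z$-ergodic component of $x$, defined by forward averages. By Mautner's phenomenon it is $N$-invariant.

\step{Step 1: $N$ preserves the field $J$ of infinite jets of the curves $W^{-\beta}(x)$ at $x$.}
Let $1\ne c\in\ker\beta$. By Proposition~\ref{prop:count}(3), the zero Oseledets space of $c$ is exactly $E^{-\beta}$. For $n\in U^\beta$, both $J$ and $n_*J$ are $c$-invariant and tangent to this space. Their first difference, say of order $k$, is a $c$-invariant section of $\operatorname{Hom}\bigl((E^{-\beta})^{\otimes k},TM/E^{-\beta}\bigr)$. This bundle has no zero exponent for $c$, so the section vanishes by recurrence. Thus $U^\beta$ preserves $J$.

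The elements of $N$ preserving $J$ almost everywhere for $\sigma_x$ form a closed subgroup $N_x$, and $N_x\supset U^\beta$ for typical $x$. If $u\in U^\delta$ and $ux$ is typical, then $u\sigma_x=\sigma_{ux}$, so $N_x\supset u^{-1}U^\beta u$ by \eqref{eq:u}. There are infinitely many such $u$ by Proposition~\ref{prop:count}(1). The corresponding conjugates of $U^\beta$ span $N/[N,N]$. Hence $N_x=N$.

\step{Step 2: for $n\in N'$ we have $nW^{-\beta}(x)\subset W^{-\beta}(nx)$ almost everywhere.}
We may assume that $n$ lies in a root group. Choose $c\in A$ commuting with $n$, with $\beta(c)>0$. The function $f_x=t^+_{nx}\circ n$ is defined and smooth on $W^{-\beta}(x)$, and by Step 1 it vanishes to infinite order at $x$. By equivariance,
\[f_x(y)=(Dc^k)^{-1}f_{c^kx}(c^ky).\]
The distance from $c^ky$ to $c^kx$ decays exponentially. Let $k\to\infty$ along returns to a set on which sufficiently many derivatives of $f$ are bounded. We get $f_x=0$. So $nW^{-\beta}(x)$ lies in $W^s_z(nx)$ by \eqref{eq:level}, and it also lies in $W^s_{c'}(nx)$. The claim follows.

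\step{Step 3: $\mu$ is $L$-invariant and $Z$-ergodic.}
By Proposition~\ref{prop:facts}(b), for almost every $x$ there is a typical point $x_1=vy$ with $y\in W^{-\beta}(x)$ and $1\ne v\in U^{-\beta}$. Then $\sigma_{x_1}=\sigma_x$.

The element $v$ normalizes $U^\delta N'$ and centralizes $U^\delta$. So for $n\in N'$ we can write $vnv^{-1}=u(n)n'$ with $u(n)\in U^\delta$, where $n\mapsto n'$ is a diffeomorphism of $N'$. The homomorphism $n\mapsto u(n)$ is onto, since $[\mathfrak g^{-\beta},\mathfrak g^{\beta+\delta}]=\mathfrak g^\delta$.

For almost every $n$, both $nx$ and $n'x_1$ are generic for $\sigma_x$. By Step 2, the point $u(n)n'x_1=vny$ is forward asymptotic to $nx$ under $Z$, so it is generic for $\sigma_x$ too. As $u(n)$ commutes with $Z$, we get $u(n)\sigma_x=\sigma_x$. Thus $\sigma_x$ is $U^\delta$-invariant, and by symmetry it is $U^{-\delta}$-invariant. It is therefore invariant under $L$ and $A$, and so equals $\mu$.

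Proposition~\ref{prop:center} now shows that $N$ is ergodic. By Lemma~\ref{lem:gap}, $L$ has a spectral gap on $L^2_0(\mu)$.

\step{Step 4: $Z$ acts isometrically on $E^\pm$.}
The plane field $E=E^+\oplus E^-$ is the zero Oseledets space of $z$, so it is $L$-invariant. Put $\varphi(g,x)=\log|\det D_xg|_E|$. For $l\in L$,
\[\varphi(z^t,lx)-\varphi(z^t,x)=\varphi(l,z^tx)-\varphi(l,x).\]
The right side is bounded in $L^2$ uniformly in $t$, and $\varphi(z^t,\cdot)$ has mean zero. By the spectral gap, the cocycle $\varphi(z^t,\cdot)$ is bounded in $L^2$, hence a coboundary. So $Z$ preserves a measurable area on $E$.

The line field $E^+$ is not $L$-invariant, since otherwise $\lambda^+$ would extend to a nonzero homomorphism $L\to\R$. As $L$ has no subgroup of index $2$, some $L$-translate of $E^+$ differs from both $E^+$ and $E^-$. This translate is $Z$-invariant, so it differs from them almost everywhere.

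Three invariant lines and an invariant area give measurable nonzero vectors $e^\pm(x)\in E^\pm(x)$ that $Z$ preserves up to sign. By $Z$-ergodicity, each $a\in A$ multiplies them by $e^{\lambda^\pm(a)}$ up to sign.

\step{Step 5: homoclinic points.}
Let $\Psi_x^\pm\colon\R\to W^\pm(x)$ be the parametrizations from Lemma~\ref{lem:slow} with initial velocities $e^\pm(x)$. Consider the closed set
\[\Lambda(x)=\{(r,t)\in\R^2:\Psi^+_x(r)=\Psi^-_x(t)\}.\]
Up to the four changes of sign it is $Z$-invariant, hence almost everywhere constant. As $A$ is connected, $\Lambda(x)$ is then invariant under all the maps $(r,t)\mapsto(e^{\lambda^+(a)}r,e^{\lambda^-(a)}t)$. We contradict this by finding an isolated point of $\Lambda(x)$ with $r\ne0$.

The element $c=zb$ has unstable manifolds $W^+$ and stable manifolds $H^-$. Take a compact Pesin set $K$ of typical points with $\mu(K)>1/2$, and a measurable partition subordinate to $W^+$. For every $k$, the set $c^{-k}K$ has conditional measure at least $1/4$ in a set of atoms of total measure at least $1/4$. These conditional measures are nonatomic, while the arcs $c^{-k}W^+_{\mathrm{loc}}(y)$, $y\in K$, become uniformly short. So there are leaves of $W^+$ containing arbitrarily many points of $K$, none in the local leaf of another.

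Two such points $x,y$ are close enough that $W^+_{\mathrm{loc}}(y)$ meets $H^-_{\mathrm{loc}}(x)$ transversally. The intersection point is $w=\Psi_x^+(r)$ for some $r\ne0$.

Let $w'=\Psi^-_x(t)$ be the point of $W^-(x)$ with $t_x^-(w')=t^-_x(w)$. By \eqref{eq:level}, $d(z^kw,z^kw')\to0$. By Step 4, Lusin's theorem and recurrence, $z^kw\to w$ and $z^kw'\to w'$ along a common subsequence. Hence $w=w'$ and $(r,t)\in\Lambda(x)$. This point is isolated, because $W^+(x)$ is transverse at $w$ to $H^-(x)\supset W^-(x)$. Theorem~\ref{thm:B} is proved. \qed

\section{Proof of Theorem~\ref{thm:C}: the invariant lattice}

Let $d=\dim M$. By cocycle superrigidity \cite{FM}, the fiberwise derivative cocycle is cohomologous to the product of a representation $\pi$ of $G$ on $\R^d$ and a commuting compact cocycle. Ruelle's inequality shows that $\pi$ is nontrivial. Since $d\le v(G)+2$, it has exactly one nontrivial irreducible summand $V$, of one of these types:
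\begin{enumerate}[label=(\roman*)]
\item $G=\SL(n,\R)$ and $\dim V=n$;
\item $G=\Sp(2n,\R)$ and $\dim V=2n$;
\item $G$ acts as $\SO(V)^\circ$, in signature $(n,n)$ with $n\ge4$ or $(n,n+1)$ with $n\ge2$;
\item $G=G_2$ and $\dim V=7$, so $V$ has an invariant quadratic form and cross product.
\end{enumerate}
Either $\pi=V$, or $\pi=V\oplus\R$ with $V$ of type (i) or (ii). The nonzero weights have multiplicity one and form a single Weyl orbit. As $\mu$ is $G$-invariant, $c_\lambda>0$ for every nonzero weight $\lambda$.

The compact cocycle acts by a sign on each summand. If $\pi\ne V$, we pass to the orientation cover of $M$ and use positively oriented frames, so that the sign on $V$ determines the other sign. We thus have an ergodic extension $(\hat X,\hat\mu)$ of $(X,\mu)$, of degree at most $2$, with measurable frames $\psi_x\colon\R^d\to T_xM$ satisfying
\[Dg\circ\psi_x=\psi_{gx}\circ\pi(g).\]
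By Moore's theorem, every noncompact closed subgroup of $G$ is ergodic on $\hat X$.

\subsection{Translations}\label{ss:transl}
Call a subspace $E\subset V$ \emph{special} if it is the eigenspace of the least eigenvalue of some $c\ne1$ conjugate into $A$. In type (i) these are all proper nonzero subspaces. In types (ii) and (iii) they are the nonzero isotropic subspaces. In type (iv) they are the isotropic lines, and the isotropic planes on which the cross product vanishes. A vector is \emph{special} if it lies on a special line.

\begin{lemma}\label{lem:zeta}
For special vectors $v$ there are fiber-preserving automorphisms $\zeta(v)$ of $(\hat X,\hat\mu)$ with $g\zeta(v)g^{-1}=\zeta(\pi(g)v)$. On each special subspace, $\zeta$ is a continuous homomorphism. For $v\ne0$, the curve $t\mapsto\zeta(tv)x$ is almost surely smooth and injective in $M$, with initial velocity $\psi_x(v)$.
\end{lemma}

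\begin{proof}
Let $E$ and $c$ be as above. Lemma~\ref{lem:slow} gives parametrizations $\Psi^E_x\colon E\to W^E(x)$ of the strongest stable manifolds of $c$, with derivative $\psi_x|_E$ at $0$.

These do not depend on $c$. By uniqueness, commuting choices give the same maps. So we may take $c$ central in a Levi subgroup of the parabolic stabilizer of $E$. Such Levi subgroups are conjugate by elements $n$ of the unipotent radical. Since $c^knc^{-k}\to1$, the element $n$ maps $W^E(x)$ to $W^E(nx)$. The map $(\Psi^E_{nx})^{-1}n\Psi^E_x$ is an arbitrarily large magnification of maps with bounded $C^2$ norm, so it is linear, and hence the identity. It follows that the parametrizations are $G$-equivariant. Uniqueness also gives $\Psi^\ell_x=\Psi^E_x|_\ell$ for lines $\ell\subset E$.

For typical $y\in W^E(x)$, the linear part of $(\Psi^E_y)^{-1}\Psi^E_x$ is unchanged when $c$ is applied to both points. Along simultaneous returns to a Lusin set it tends to $\pm I$. So it equals $I$ for exactly one lift of $y$ to $\hat X$. We define $\zeta(v)x$ to be this lift of $\Psi^E_x(v)$.

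Let $\ell$ be the weight space of a weight $\lambda\ne0$. The leafwise measure on $W^\ell(x)$, read in $\Psi^\ell_x$, is a $\ker\lambda$-invariant function of $x$. So it is almost everywhere a fixed nonatomic measure, which is proportional to its translate by almost every one of its points. Such a measure has the form $e^{\kappa t}dt$, and equivariance under $A$ gives $\kappa=0$. Hence $\zeta(v)$ is defined almost everywhere and preserves $\hat\mu$. The other assertions follow from the construction.
\end{proof}

\begin{proposition}\label{prop:group}
In types \textup{(i)}, \textup{(iii)} and \textup{(iv)}, $\zeta$ extends to an action of $V$. In type \textup{(ii)}, the flows along the weight spaces generate an action of the Heisenberg group of $V$. In all cases $G$ normalizes this action in the standard way.
\end{proposition}

\begin{proof}
In type (i) every plane is special, so there is nothing to prove.

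\step{Types \textup{(ii)} and \textup{(iii)}.}
Write $\langle v,w\rangle$ for the invariant form and $\{v,w\}$ for the commutator of $\zeta(v)$ and $\zeta(w)$. The commutator does not change if we add to $v$ or $w$ a special vector orthogonal to both. For orthogonal hyperbolic pairs $(e_1,f_1)$ and $(e_2,f_2)$ this gives
\begin{equation}\label{eq:comm}
\{se_1,tf_1\}=\{s(e_1+e_2),tf_1\}=\{s(e_1+e_2),tf_2\}=\{se_2,tf_2\}.
\end{equation}
So this element commutes with the flows along all $e_i$ and $f_i$ in a maximal system of orthogonal hyperbolic pairs. It is therefore biadditive in $(s,t)$, and equals $\theta_{st}$ for a flow $\theta$.

In type (ii) these are the Heisenberg relations. The short root groups generate $G$, and they move each weight vector within an isotropic coordinate plane. So $G$ acts by the standard automorphisms.

In type (iii) we may exchange $e_2$ and $f_2$ in \eqref{eq:comm}, which gives $\theta_t=\theta_{-t}$. So all the $\zeta(v)$ commute. Let $V_0$ be the span of the $e_i$ and $f_i$. If $V_0\ne V$, also fix an isotropic vector $v_0\notin V_0$. The flows along this basis define an action $\zeta_0$ of $V$.

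The set of isotropic $v$ with $\zeta=\zeta_0$ on $\R v$ is closed under sums of orthogonal vectors. It contains every isotropic vector of $V_0$, whose $e$-part and $f$-part are orthogonal. It also contains the quadric of isotropic vectors in $v_0+V_0$, since any two points of this quadric are joined by a chain of lines lying on it. Hence $\zeta=\zeta_0$. This argument used only that $\zeta$ is additive on isotropic planes.

\step{Type \textup{(iv)}.}
It suffices to prove that additivity. Let $v,w$ be isotropic and orthogonal, with $v\times w\ne0$. The group $G$ is transitive on such pairs, with noncompact stabilizers. The vectors $v,w,v\times w$ span the stable space of an element with exponents $-1,-1,-2$ on them.

As in Lemma~\ref{lem:zeta}, the maps $\zeta(v)$, $\zeta(w)$ and $\zeta(v+w)$ translate the slow coordinate by $v$, $w$ and $v+w$. So $\zeta(v+w)^{-1}\zeta(v)\zeta(w)x$ is a lift of a point $\zeta(\kappa\,v\times w)x$. The number $\kappa$ and the choice of lift are invariant under the stabilizer of $(v,w)$, hence independent of $x$. By transitivity they are independent of $(v,w)$, and letting $v,w\to0$ identifies the lift. Thus for all orthogonal isotropic $v,w$,
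\[\zeta(v)\zeta(w)=\zeta(v*w),\qquad v*w=v+w+\kappa\,v\times w .\]

Suppose $\kappa\ne0$. Take weight vectors $e_0,e_i,f_i$ of weights $0,\epsilon_i,-\epsilon_i$, where $\epsilon_1+\epsilon_2+\epsilon_3=0$. Put $v=e_1$, $w=e_2$ and $v'=e_3+sf_1$. There is $s\ne0$ for which
\[\langle v*w,v'\rangle=\langle v,w*v'\rangle=s\langle e_1,f_1\rangle+\kappa\langle e_1\times e_2,e_3\rangle=0 .\]
Then $\zeta(q)=\zeta(q')$, where $q=(v*w)*v'$ and $q'=v*(w*v')$. Modulo $\R e_0$, the difference $q-q'$ is $\kappa^2s\,(e_1\times e_2)\times f_1$, a nonzero multiple of $e_2$.

The map $\zeta$ is injective on lines, so $q$ and $q'$ are not proportional. Their stabilizers then generate $G$ and commute with $\zeta(q)$. This gives $\zeta(2q)=\zeta(q)$, a contradiction. Hence $\kappa=0$.
\end{proof}

Let $\cN$ be the Heisenberg group if the central flow $\theta$ is nontrivial, and let $\cN=V$ otherwise. By Mackey's point realization theorem, the action of $G\ltimes\cN$ on $\hat X$ is induced from a Borel action of $\Gamma\ltimes\cN$ on a finite extension $(\hat M,\hat\nu)$ of $(M,\nu)$.

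The kernel of the $\cN$-action is $G$-invariant, so its image in $V$ is trivial. If $\Ad\gamma$ has an eigenvalue off the unit circle, then $\gamma$ contracts a subgroup of $\cN$ with nontrivial image in $V$. Lemma~\ref{lem:pinsker} now gives conclusion (1) of Theorem~\ref{thm:main}.

\subsection{Case I: $\pi=V$, or $\cN$ is a Heisenberg group}
Let $m\colon\hat X\to M\subset\R^D$ be the position in the fiber.

\begin{lemma}\label{lem:smooth}
There is a vector space $\mathcal A$ of measurable functions on $\hat X$, containing the coordinates of $m$, with the following property. For $f\in\mathcal A$ and special $v$, the function $f$ has a version that is smooth along almost every orbit of $\zeta(\R v)$, and its derivative $D_vf$ lies in $\mathcal A$.
\end{lemma}

\begin{proof}
Apply cocycle superrigidity to the algebraic group of $k$-jets of diffeomorphisms of $(\R^d,0)$, and conjugate the resulting reductive subgroup into $\GL(d,\R)$. We obtain $k$-jets of charts $h^k_x\colon(\R^d,0)\to(M,m(x))$, with derivative $\psi_x$, such that $g\circ h_x^k=h^k_{gx}\circ\pi(g)$. By this equation their coefficients are tempered along $A$-orbits. Let $\mathcal A$ be the span of the Taylor coefficients of all the $h^k_x$, viewed as maps to $\R^D$.

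We may assume that $v$ has weight $\lambda$. Choose $c\in A$ with $\lambda(c)=-1$. Given $l$, take $K$ large and let $\tilde h_x$ be the polynomial representative of $h_x^K$ in exponential coordinates. Consider the $l$-jets at $tv$ of the maps
\[c^{-n}\circ\tilde h_{c^nx}\circ\pi(c^n).\]
The maps $c\circ\tilde h_x$ and $\tilde h_{cx}\circ\pi(c)$ agree to order $K$ at $0$. So consecutive jets differ by $O(e^{(C_l-K)n})$, where $C_l$ does not depend on $K$. Hence they converge, locally uniformly in $t$, to invertible jets $H_x(t)$. The limit does not depend on the representatives, so it is $A$-equivariant. By uniqueness in Lemma~\ref{lem:slow}, it is centered at $m(\zeta(tv)x)$.

For $k\le l$ write $h^k_{\zeta(tv)x}=H_x(t)\circ T(x,t)$. Then
\[T(ax,e^{\lambda(a)}t)=\pi(a)\,T(x,t)\,\pi(a)^{-1}\qquad(a\in A).\]
For fixed $t$, each coefficient of $T(\cdot,t)$ is an eigenfunction of $\ker\lambda$ with positive eigenvalues. By recurrence and ergodicity it is constant. The displayed relation then shows that $T$ is smooth in $t>0$.

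So $t\mapsto h^k_{\zeta(tv)x}$ agrees almost everywhere on $t>0$ with a $C^{l-k}$ function, and $l$ is arbitrary. Its derivative at $t=1$ is linear in the $(k+1)$-jet $H_x(1)$, and hence in $h^{k+1}_{\zeta(v)x}$.
\end{proof}

Fix special vectors $w_1,\dots,w_k$ and an integer $l$. By repeated use of Taylor's formula, there are sets $K$ of measure arbitrarily close to $1$ such that
\begin{equation}\label{eq:taylor}
m\bigl(\zeta(s_kw_k)\cdots\zeta(s_1w_1)x\bigr)=\sum_{|I|\le l}\frac{s^I}{I!}\,D_{w_1}^{I_1}\cdots D_{w_k}^{I_k}m(x)+O(|s|^{l+1})
\end{equation}
whenever all $k+1$ vertices of this path lie in $K$.

\begin{lemma}\label{lem:center}
If $\theta$ is nontrivial, then as $t\downarrow0$ the quotient $(m\circ\theta_t-m)/t$ converges in measure to a vector field $\xi$ transverse to $\psi_x(V)$. In particular $\dim\cN=d$.
\end{lemma}

\begin{proof}
The flow $\theta$ commutes with $G$. So for small $t>0$, the function $F_t=\log|m\circ\theta_t-m|$ is almost everywhere finite. For $g$ in a compact set, $|F_t\circ g-F_t|$ is bounded by an $L^2$ function independent of $t$. Property (T), applied to truncations of $F_t$, gives constants $a_t$ with $\|F_t-a_t\|_2\le C$. Chebyshev's inequality and the triangle inequality then give $a_{2t}\le a_t+C'$. Hence $m\circ\theta_t-m$ does not vanish to infinite order in measure as $t\downarrow0$.

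Since $\theta_{s^2}$ is a commutator, \eqref{eq:taylor} expands $m\circ\theta_t-m$ in measure in powers of $\sqrt t$. Let $t^{k/2}\xi$ be the first nonzero term. The identity
\[m\circ\theta_{2t}-m=(m\circ\theta_t-m)\circ\theta_t+(m\circ\theta_t-m)\]
gives $2^{k/2}=2$, so $k=2$. The field $\xi$ is $G$-invariant. So the law of $\psi_x^{-1}\xi(x)$ is a $\pi(G)$-invariant probability measure, and is carried by fixed vectors.
\end{proof}

Fix a special basis of $V$, consisting of weight vectors in type (ii). Let $\|\cdot\|$ be a homogeneous norm on $\cN$. Choose basis vectors $w_1,\dots,w_k$ so that $s\mapsto\exp(s_kw_k)\cdots\exp(s_1w_1)$ is a submersion at some point of $(-1,1)^k$ lying over the identity. The image of the uniform probability on $[-r,r]^k$ then dominates a fixed multiple of normalized Haar measure on a ball of radius comparable to $r$.

Take $K$ so that \eqref{eq:taylor} holds with $l=2$ for this word followed by its reverse. Apply the one-dimensional density theorem and Egorov's theorem $k$ times. We get a set $K'\subset K$ of almost the same measure such that, uniformly for $x\in K'$, the proportion of $s\in[-r,r]^k$ whose path from $x$ has a vertex outside $K$ tends to $0$ with $r$.

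Suppose $x,nx\in K'$ and $n$ is small. Then some path from $x$ and some path from $nx$, both with vertices in $K$ and steps $O(\|n\|)$, combine to a word representing $n$. Write $n=\zeta(v)\theta_t$ in exponential coordinates, omitting $t$ if $\cN=V$. By Lemma~\ref{lem:center}, the commutator terms in \eqref{eq:taylor} add up to $t\xi(x)$. So
\[m(nx)-m(x)=\psi_x(v)+t\xi(x)+O(|v|^2+\|n\|^3).\]
The error is $o(|v|+|t|)$. Therefore, for almost every $x$, the group $\cN$ is covered up to a null set by countably many sets on which $n\mapsto m(nx)$ is bi-Lipschitz.

Since $\dim\cN=d$, almost every $\cN$-orbit in $\hat M$ projects to a set of positive Lebesgue measure, and its Haar measure projects to an absolutely continuous measure. There can be only countably many such orbits. So $\nu$ is absolutely continuous, and by ergodicity $\hat\nu$ is carried by finitely many orbits. Each has the form $\cN/\Lambda$ with $\Lambda$ a lattice.

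A finite-index subgroup of $\Gamma$ preserves one of these orbits and acts on it by affine maps. It thus preserves the image of $\Lambda$ in $V$, which is a lattice. The deck involution of $\hat X$, if there is one, conjugates $\zeta(v)$ to $\zeta(-v)$. This proves conclusions (2) and (3) in Case I.

\subsection{Case II: $\pi=V\oplus\R$ and $\cN=V$}
Here we do not show that the orbits close up, and we do not classify $\nu$. We prove (2) by finding a rational parabolic subgroup.

The group $G\ltimes(V\times V)$ acts on $L^2(\hat X\times_B\hat X)$. This gives a $G$-equivariant projection-valued measure on $B\times V^*\times V^*$. Let $\Pi$ be the subrepresentation of $G$ on which both frequencies are nonzero.

\begin{lemma}\label{lem:weak}
Let $f_1\ge0$ be continuous and compactly supported on $V$, with $f_1(0)>0$ and $\|f_1\|_2=1$. There are unit vectors in $\Pi$ whose matrix coefficients converge pointwise to that of $f_1\in L^2(V)$.
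\end{lemma}

\begin{proof}
Identify $\hat X$ measurably with a disjoint union of copies of $X$. Let $\hat\mu_x$ be the fiberwise conditional measures, and let $B(x,r)$ be the ball in the fiber and sheet of $x$. The function $-\int\log\hat\mu_x(B(x,r))\,d\hat\mu$ is monotone in $r$ and is $O(\log(1/r))$. Averaging over dyadic scales, we find $r_j\to0$ such that, for every $R$,
\[\sup_j\int\log\frac{\hat\mu_x(B(x,Rr_j))}{\hat\mu_x(B(x,r_j/R))}\,d\hat\mu<\infty .\]
Put $u_j(x,y)=r_j^{-1}\psi_x^{-1}\exp_x^{-1}(y)$ for $y$ near $x$ on the same sheet. Let $\tau_{x,j}$ be the image of $\hat\mu_x$ under $u_j(x,\cdot)$. After normalization on the unit ball, the $\tau_{x,j}$ form a tight family of random Radon measures on $\R^d$. Every limit has $0$ in its support.

For every set $E$ we have $\int\hat\mu_x(E\cap B(x,r))/\hat\mu_x(B(x,r))\,d\hat\mu\le C\hat\mu(E)$. Together with Lusin's theorem and the density theorem, this gives the following for fixed $g$, $v$ and $R$. For $x$ outside a set of measure $o(1)$, and for all but a proportion $o(1)$ of the points $y\in B(x,Rr_j)$,
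\begin{gather*}
u_j(gx,gy)=\pi(g)u_j(x,y)+o(1),\\
u_j(x,\zeta(r_jv)y)=u_j(x,y)+v+o(1),\qquad u_j(\zeta(r_jv)x,y)=u_j(x,y)-v+o(1).
\end{gather*}
As $\zeta$ preserves $\hat\mu_x$, every limit of the $\tau_{x,j}$ is invariant under translation by $V$. It is thus the product of Lebesgue measure on $V$ and a measure on $\R$.

Let $f=f_1\otimes f_2$, where $f_2\ge0$ is a bump function at $0\in\R$, and put
\[F_j(x,y)=f(u_j(x,y))\big/\|f\|_{L^2(\tau_{x,j})} .\]
These are unit vectors. By the first relation and the product structure of the limits, $\langle F_j\circ g,F_j\rangle\to\langle f_1\circ\pi(g),f_1\rangle$.

For large $v$, the translates of $F_j$ by the maps $\zeta(ir_jv)$, $i\in\Z$, in either variable are asymptotically orthogonal. So the projections of $F_j$ to the vectors fixed by either copy of $V$ tend to $0$. Projecting $F_j$ to $\Pi$ and normalizing proves the lemma.
\end{proof}

Let $Q$ be the stabilizer of a line $\ell_0\subset V^*$, so that $G/Q=\mathbb P(V^*)$. Use the notation of \S\ref{ss:Q}. The direction of the first frequency is a system of imprimitivity for $\Pi$. By Mackey's theorem $\Pi=\operatorname{Ind}_Q^G\sigma$, where $\sigma$ carries an equivariant projection-valued measure on $B\times(\ell_0\smallsetminus0)\times(V^*\smallsetminus0)$.

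\step{Step 1: $\sigma$ has almost invariant vectors for $LN$.}
This is the case of equality in Herz's majorization. Let $K<G$ be maximal compact. Let $\eta=\eta_0*\eta_0$, where $\eta_0$ is a symmetric, bi-$K$-invariant, continuous and compactly supported probability density.

The $K$-fixed vectors of $\Pi$ correspond isometrically to the $(K\cap Q)$-fixed vectors $\phi$ of $\sigma$. On these, the quadratic form of $\Pi(\eta)$ is $\int_Q\langle\sigma(q)\phi,\phi\rangle\,d\tilde\eta(q)$. Here $\tilde\eta$ is a positive measure, independent of $\sigma$, with positive density near $1$. Taking $\sigma$ trivial shows that its mass is the norm of $\eta$ on $L^2(G/Q)$.

On the other hand, $L^2(V)\cong L^2(V^*)$ weakly contains $L^2(G/Q)$, because the group of scalars is amenable. By Lemma~\ref{lem:weak}, $\|\Pi(\eta)\|$ is therefore at least the mass of $\tilde\eta$. So $\sigma$ has almost invariant vectors for $Q^\circ$.

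By relative property (T), $\sigma$ then has almost $L$-invariant unit vectors that are fixed by $N$. Their spectral measures are $N$-invariant probability measures, and are almost $L$-invariant in total variation.

\step{Step 2: these measures lie over countably many $Q$-orbits in $B$.}
A probability measure on a vector space that is invariant under a unipotent group is carried by fixed vectors. The $N$-fixed vectors in $V^*$ form the line $\ell_0$. So our measures live on pairs of proportional frequencies.

Let $\mathcal L$ be the countable $\Gamma$-invariant set of lines $\ell\subset V^*$ for which $\ell\smallsetminus0$ has nonzero spectral projection in $L^2(\hat M)$. Over $g\Gamma$, the spectral type of $V\times V$ is the product of two copies of the $g$-translate of the spectral type of $L^2(\hat M)$. By Fubini's theorem, it gives no mass to nonzero proportional pairs outside the lines of $g\mathcal L$. Hence our measures project into $\{g\Gamma:g^{-1}\ell_0\in\mathcal L\}$. This set is a countable union of orbits $Q/(Q\cap\Gamma_i)$, where the $\Gamma_i$ are conjugates of $\Gamma$.

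\step{Step 3: a rational parabolic subgroup.}
Let $H_i$ be the Zariski closure of $Q\cap\Gamma_i$, and discard the orbits that carry no mass. Then $Q/H_i$ carries an $N$-invariant probability measure, so $N$ has a fixed point in it. Thus $N\subset H_i$.

Suppose the unipotent radical of every $H_i$ is strictly larger than $N$. By the Borel--Tits theorem, each $H_i$ then lies in a parabolic subgroup properly contained in $Q$. There are finitely many conjugacy classes of these. Pushing our measures forward and taking a limit gives an $L$-invariant probability measure on a finite union of nontrivial flag manifolds of $L$, which is impossible. So $N$ is the unipotent radical of some $H_i$.

By Margulis's arithmeticity theorem, $\Gamma_i$ is arithmetic for a structure on $\mathbf G$ over a number field $k\subset\R$, and $\mathbf G$ is compact at all other archimedean places. The group $H_i^\circ$ is defined over $k$, and hence so are $N$ and its normalizer $Q$. Thus $\mathbf G$ is $k$-isotropic, which forces $k=\Q$.

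By Tits's classification \cite{Ti}, a $\Q$-form of $\SL_n$, $n\ge3$, or of $\Sp_{2n}$ in which the stabilizer of a line is defined over $\Q$ is split. So $V$ is defined over $\Q$, and a finite-index subgroup of $\Gamma_i$ preserves a lattice in $V$. The same then holds for $\Gamma$. This proves conclusion (2), and completes the proofs of Theorems~\ref{thm:C} and~\ref{thm:main}. \qed

\end{document}
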